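# The corona theorem for arbitrary closed subsets of Lipschitz graphs and chord-arc curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the corona theorem for the complement of an arbitrary closed subset of a chord-arc curve, with bounds independent of the subset. This removes the homogeneity hypothesis from NewDelman's theorem and solves Jones's problem for Lipschitz graphs. We also prove the corona theorem for complements of uniformly disconnected sets, and an iterated-logarithm bound valid for every bounded plane domain.

## 1. Introduction

Holomorphic functions $f_1,\dots,f_n$ on $\Omega$ are *corona data* if $0<\delta\le\max_i|f_i|\le1$ on $\Omega$. *Corona solutions* are functions $g_i\in H^\infty(\Omega)$ with $\sum f_ig_i=1$.

### Previous results

Carleson [2] proved that solutions exist in the disc. For $\Omega=\widehat{\mathbb C}\setminus E$, the results closest to ours give solutions in the following cases.

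* $E$ is a homogeneous subset of a line (Carleson [3]; see also Jones and Marshall [12]), or any closed subset of a line (Garnett and Jones [6]).
* $E$ is a closed subset of a $C^{1+\alpha}$ curve (Moore [13]), or of certain smooth curves that need not be Dini-smooth (Enríquez-Salamanca and González [5]).
* $E$ is a *homogeneous* subset of a Lipschitz graph, meaning that $E\cap B(z,r)$ has length at least $cr$ for all $z\in E$ and $r>0$ (NewDelman [14], who also reports an unpublished proof by Jones).
* $E$ is a square Cantor set whose relative gaps at stage $\nu$ are $o(1/\log\log\nu)$ (Handy [7]).

The problem for subsets of Lipschitz graphs was proposed by Jones [11]. To my knowledge it has remained open even for general $C^1$ curves.

### New results

An *$M$-chord-arc curve* is a Jordan curve through $\infty$ whose bounded subarcs have length at most $M$ times the distance between their endpoints, or a Möbius image of such a curve. Every Lipschitz graph is chord-arc.

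**Theorem A.** *Let $E$ be any proper closed subset of an $M$-chord-arc curve. Then all corona data on $\widehat{\mathbb C}\setminus E$ have solutions with $\|g_i\|_\infty\le C(n,\delta,M)$.*

A compact set $E\subset\mathbb C$ is *uniformly disconnected*, with constant $c_0>0$, if no finite chain in $E$ joins two distinct points $z,z'$ in steps of length at most $c_0|z-z'|$.

**Theorem B.** *If $E$ is uniformly disconnected, all corona data on $\widehat{\mathbb C}\setminus E$ have solutions with $\|g_i\|_\infty\le C(n,\delta,c_0)$.*

This covers all square Cantor sets with relative gaps bounded below, such as the product of two middle-thirds sets. These lie outside the range of [7].

Put $\log_0t=t$ and $\log_{m+1}t=\log(3+\log_mt)$.

**Theorem C.** *Let $\Omega$ be any open subset of the unit disc, let $0<\varepsilon<1$, and let $m\ge1$. Corona data on $\Omega$ have solutions on $\{z\in\Omega:\operatorname{dist}(z,\partial\Omega)>\varepsilon\}$ that are bounded by $C(n,\delta,m)\log_m(1/\varepsilon)$.*

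We do not settle the corona problem for all plane domains.

### Method

Section 2 reduces the corona problem to the summability of a quantity over dyadic squares. Sections 3 and 4 prove an estimate for this quantity on arbitrary open sets. Geometry enters only in Sections 5–7.

The antisymmetric correction in Section 2 is Hörmander's [8], and its use through duality follows Wolff. The idea that small growth of an $L^1$ norm across scales forces approximate positivity comes from Ayoush, Stolyarov and Wojciechowski [1] and Stolyarov [15]. We apply it to the trace norm of Hankel forms. The determinant argument is in the spirit of Colding and Minicozzi [4], and the cancellation of Taylor coefficients is in the spirit of Vitushkin's localization method.

### Notation

Let $\mathcal D$ be the family of half-open dyadic squares. A square $Q$ has side $\ell(Q)$, centre $z_Q$, concentric dilates $3Q,5Q,\dots$, ancestors $Q^{(\nu)}$, and parent $\widehat Q=Q^{(1)}$. Note that $(2^{\nu+1}+1)Q\subset3Q^{(\nu)}$. Unmarked integrals are with respect to area. The Cauchy transform $\mathcal C$ is convolution with $1/(\pi z)$.

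Let $\mathcal P_k$ be the space of polynomials of degree less than $k$, with the $\ell^2$ norm of the coefficients. A product of unit polynomials has norm comparable to $1$, with constants depending on the degrees. Factorization shows that a unit $p\in\mathcal P_k$ satisfies
$$|p(w)|\ge c_k\prod_l|w-w_l|\qquad(|w|\le1),\tag{1.1}$$
where the $w_l$ are its zeros of modulus at most $2$.

Let $\Omega\subset\mathbb C$ be open, let $F$ be holomorphic on $\Omega$ with $|F|\le1$, and let $h\in C_c^\infty(\Omega)$. Put
$$V=\|\bar\partial h\|_1,\qquad H_p=h\,p(F),\qquad \sigma_Q(H)=\frac1{\ell(Q)}\int_{3Q}|H|,$$
$$\gamma_k(Q)=\min\{\sigma_Q(H_p):p\in\mathcal P_k,\ \|p\|=1\}.$$
Here $H_p$ is extended by zero, so that $\bar\partial H_p=p(F)\bar\partial h$. We say that $F$ *satisfies* $\mathrm S(k,N)$ if
$$\sum_{Q\in\mathcal D}\gamma_k(Q)\le NV\qquad\text{for all }h\in C_c^\infty(\Omega).$$

## 2. A criterion for solvability

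**Proposition 2.1.** *If the corona data $f_1,\dots,f_n$ all satisfy $\mathrm S(k,N)$, with $N\ge1$, then they have solutions bounded by $C(n,\delta,k)N$.*

*Proof.* Implicit constants depend only on $n,\delta,k$. Dot products are bilinear.

**Step 1: duality.** Let $r\in[\delta/4,\delta/2]^n$ and $w\in\mathbb C^n$. Define $g_r(w)=\mathbf e_i/w_i$, where $i$ is the least index with $|w_i|>r_i$. Put $g_r(w)=0$ if there is no such index. Then $|g_r|\le4/\delta$ and $f\cdot g_r(f)=1$.

Given $a\in C_c^\infty(\Omega)^n$, put $h_{\alpha\beta}=f_\alpha a_\beta-f_\beta a_\alpha$, $h=(h_{\alpha\beta})$ and $V=\|\bar\partial h\|_1$. Then
$$(g_r-g_{r'})(f)\cdot a=\sum_{\alpha,\beta}g_{r',\alpha}(f)\,g_{r,\beta}(f)\,h_{\alpha\beta}.\tag{2.1}$$
The same identity holds with $\bar\partial a,\bar\partial h$ in place of $a,h$.

Fix $r^0$ and put $g^0=g_{r^0}(f)$. It suffices to prove, for all $a$, that
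$$\Big|\int g^0\cdot\bar\partial a\Big|\lesssim NV.\tag{2.2}$$
Indeed, Hahn–Banach then gives functions $b_{\alpha\beta}$ with $\|b_{\alpha\beta}\|_\infty\lesssim N$ and $\int g^0\cdot\bar\partial a=\sum\int b_{\alpha\beta}\bar\partial h_{\alpha\beta}$ for all $a$. By Weyl's lemma, the functions
$$g_\beta=g^0_\beta-\sum_\alpha(b_{\alpha\beta}-b_{\beta\alpha})f_\alpha$$
agree almost everywhere with holomorphic functions, and $f\cdot g=1$.

**Step 2: a grid.** Put
$$m=n^2k,\qquad\eta_j=\frac\delta4(3m+3)^{-j},\qquad\eta=\frac{\eta_m}{10m+2}.$$
Apply $\mathrm S(k,N)$ to each component of $h$, use (1.1), and multiply the resulting polynomials. This gives monic polynomials $p_Q^i$ of degree less than $m$, with zeros in $|w|\le2$, such that $\sum_{i,Q}\sigma_Q(h\,p_Q^i(f_i))\lesssim NV$.

Translate $\mathcal D$ by a random vector, uniformly distributed in a large dyadic square of side $\ell_0$. Give each translated square $Q$ of side at most $\ell_0$ the polynomials of the square $Q'\in\mathcal D$ of the same size that contains $z_Q$. Note that $Q\subset3Q'$. Put
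$$e(Q)=\sum_i\int_{\partial Q}|h|\,|p_Q^i(f_i)|\,|dz|.$$
By Fubini's theorem, the expectation of $\sum e(Q)$ is $\lesssim NV$. With probability greater than $1/2$, the support of $a$ lies in the interior of one translated square $Q_0$ of side $\ell_0$. Fix such a translation for which $\sum e(Q)\lesssim NV$.

If $\overline Q$ meets $\operatorname{supp}a$, choose $\zeta_Q$ in the intersection and multiply $p_Q^i$ by $w-f_i(\zeta_Q)$. Then multiply every $p_Q^i$ by a power of $w$ to make its degree exactly $m$. The bound on $\sum e(Q)$ persists.

We work in the finite tree of dyadic subsquares of $Q_0$ down to a fixed generation. Choose this generation so fine that each closed leaf meeting $\operatorname{supp}a$ lies in $\Omega$, and each $f_i$ oscillates by less than $\eta$ on it.

For fixed $i$, define $M_Q:\mathcal P_{m+1}\to\ell^2$ by
$$M_Qu=\Big(\int_Qu(f_i)\,f^\tau\,\bar\partial h_{\alpha\beta}\Big)_{\tau,\alpha,\beta},\qquad\tau\in\{0,\dots,m-1\}^n,$$
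with all further coordinates zero. This operator is additive in $Q$. Let $s_1(Q)\ge\dots\ge s_{m+1}(Q)$ be its singular values. Stokes' formula, applied with $u=p_Q^i$, gives $s_{m+1}(Q)\lesssim e(Q)$.

**Step 3: changing one threshold.** Call $r$ *safe for $Q$* if, for every $l$, the number $r_l$ is at distance at least $\eta$ from the moduli of the zeros of $p_Q^l$.

Suppose that $r,r'$ are safe for $Q$ and differ only in coordinate $i$. Suppose also that $u\in\mathcal P_{m+1}$ has $\|u\|\le1$, and that $|u(w)|\gtrsim1$ when $|w|$ is between $r_i$ and $r_i'$. We claim that
$$\Big|\int_{\partial Q}(g_r-g_{r'})(f)\cdot a\,dz\Big|\lesssim\|M_Qu\|+e(Q).\tag{2.3}$$

Put $\Theta_{\alpha\beta}(w)=g_{r',\alpha}(w)g_{r,\beta}(w)/u(w_i)$ when $|w_i|$ is between $r_i$ and $r_i'$, and $\Theta=0$ otherwise. By (2.1), the integrand in (2.3) is $u(f_i)\,\Theta(f)\cdot h$.

The function $\Theta$ is bounded, and it is holomorphic on the product of the $\eta$-neighbourhoods of the zero sets of the $p_Q^l$. Apply Hermite's interpolation formula in each variable, integrating over the boundaries of the $3\eta/4$-neighbourhoods. It gives a vector polynomial $P$, with bounded coefficients and degree less than $m$ in each variable, such that
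$$|\Theta(w)-P(w)|\lesssim\sum_l|p_Q^l(w_l)|$$
on the product of the $\eta/2$-neighbourhoods. The same inequality holds on the rest of the closed unit polydisc, where the right side is at least $(\eta/2)^m$. Replacing $\Theta$ by $P$ and applying Stokes' formula proves (2.3).

**Step 4: nested intervals.** Fix $i$. We construct intervals
$$[\delta/4,\delta/2]=I_0(Q)\supset I_1(Q)\supset\dots\supset I_m(Q),\qquad|I_j(Q)|=\eta_j,$$
with the following properties.

(a) There is $u\in\mathcal P_{m+1}$ with $\|u\|\le1$ and $\|M_Qu\|\lesssim s_{j+1}(Q)$, such that $|u(w)|\gtrsim1$ for $|w|\in I_j(Q)$.

(b) For $j\ge1$, the sum of $s_j(Q)$ over the squares with $I_j(Q)\ne I_j(\widehat Q)$ is $\lesssim V$.

For $j=0$, take $u=1$. Suppose that $I_{j-1}$ has been constructed. For a square $R$, choose orthonormal singular vectors with $M_Rv_l=s_l(R)y_l$. For $Q\subset R$ put
$$\Delta_R(Q)=\sum_{l\le j}s_l(Q)-\operatorname{Re}\sum_{l\le j}\langle M_Qv_l,y_l\rangle.$$
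Let $v'_\kappa,y'_\kappa$ be singular vectors of $M_Q$, and put
$$\theta_\kappa=\tfrac12\sum_{l\le j}\big(|\langle v_l,v'_\kappa\rangle|^2+|\langle y_l,y'_\kappa\rangle|^2\big).$$
Then $0\le\theta_\kappa\le1$ and $\sum\theta_\kappa\le j$. The subtracted term in $\Delta_R(Q)$ is at most $\sum s_\kappa(Q)\theta_\kappa$. Therefore
$$\Delta_R(Q)\ge\big(s_j(Q)-s_{j+1}(Q)\big)\sum_{\kappa\le j}(1-\theta_\kappa)\ge\frac{s_j(Q)-s_{j+1}(Q)}2\sum_{\kappa\le j}|\langle v_{j+1},v'_\kappa\rangle|^2.\tag{2.4}$$

Fix a small constant $\epsilon>0$. Declare $Q_0$ to be a stopping square. Proceeding downwards, let $R$ be the nearest stopping square strictly above $Q$. Declare $Q$ to be stopping if $I_{j-1}(Q)\ne I_{j-1}(\widehat Q)$, or if $\Delta_R(Q)>\epsilon s_j(Q)$.

At a stopping square $R$, choose $I_j(R)\subset I_{j-1}(R)$ at distance at least $\eta_j$ from the moduli of the zeros of $v_{j+1}$. Then $|v_{j+1}(w)|\gtrsim1$ for $|w|\in I_j(R)$. Keep this interval until the next stopping square.

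To check (a), first suppose that $s_{j+1}(Q)\ge s_j(Q)/2$. Then the polynomial from level $j-1$ works. Otherwise, let $R$ be the smallest stopping square containing $Q$, and let $u$ be the projection of $v_{j+1}$ onto the span of $v'_{j+1},\dots,v'_{m+1}$. By (2.4), $\|u-v_{j+1}\|\le2\sqrt\epsilon$. This gives (a) if $\epsilon$ is small enough.

To check (b), partition each non-leaf stopping square $R$ into the next stopping squares and the remaining leaves. By additivity, summing over this partition gives
$$\sum_Q\Delta_R(Q)=\sum_Q\sum_{l\le j}s_l(Q)-\sum_{l\le j}s_l(R).$$
The sum over $R$ telescopes and is $\lesssim V$. Since every $\Delta_R(Q)$ is nonnegative, this controls the stopping squares of the second kind. Those of the first kind are controlled by (b) at level $j-1$, because $s_j\le s_{j-1}$.

**Step 5: conclusion.** For each $i$, choose $r_i(Q)$ in the corresponding interval $I_m(Q)$, so that $r(Q)$ is safe for $Q$ and for its four children. This is possible because there are at most $5m$ moduli to avoid.

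On a leaf $Q$ meeting $\operatorname{supp}a$, the function $g_{r(Q)}(f)$ is holomorphic. Stokes' formula and telescoping give
$$2\Big|\sum_{\text{leaves}}\int_Qg_{r(Q)}(f)\cdot\bar\partial a\Big|=\Big|\sum_{Q\ne Q_0}\int_{\partial Q}\big(g_{r(Q)}-g_{r(\widehat Q)}\big)(f)\cdot a\,dz\Big|.$$
Pass from $r(\widehat Q)$ to $r(Q)$ one coordinate at a time. For coordinate $i$, let $j$ be the largest index with $I_j(Q)=I_j(\widehat Q)$. By (2.3) and (a), this change contributes $\lesssim s_{j+1}(Q)+e(Q)$.

If $j=m$, then $s_{j+1}(Q)\lesssim e(Q)$. If $j<m$, then $s_{j+1}(Q)$ occurs in (b) at level $j+1$. The total is therefore $\lesssim NV$.

Finally, by (2.1), replacing $g_{r(Q)}(f)$ by $g^0$ on the leaves changes the left side by $\lesssim V$. This proves (2.2). ∎

## 3. Local estimates

In Sections 3 and 4, $\Omega$, $F$ and $h$ are arbitrary. Call a function $B:\mathcal D\to[0,\infty)$ *summable* if $\sum_QB(Q)\le CV$, with $C$ independent of $h$.

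### Approximate positivity

Fix $k$. For any square $S$, consider the symmetric bilinear form
$$M_S(p,q)=\int_S\bar\partial H_{pq}\qquad(p,q\in\mathcal P_k).$$
By Takagi's factorization, there is an orthonormal basis $(e_i)$ in which $M_S$ is diagonal with entries $s_i\ge0$. Its trace norm is $\|M_S\|_1=\sum s_i$. Put $A_S(p)=\sum s_i|\langle p,e_i\rangle|^2$. Then
$$|M_S(p,q)|^2\le A_S(p)A_S(q).\tag{3.1}$$

Let $p\mapsto p^*$ denote conjugation of the coordinates in this basis. For a square $S'\subset S$, put
$$\Delta(S')=\|M_{S'}\|_1-\operatorname{Re}\sum_iM_{S'}(e_i,e_i).$$
If $(e_i',s_i')$ are Takagi data for $S'$, direct expansion gives
$$2\Delta(S')=\sum_is_i'\|e_i'^*-e_i'\|^2,\qquad M_{S'}(p,p^*)-A_{S'}(p)=\sum_is_i'\langle p,e_i'\rangle\langle e_i'^*-e_i',p\rangle.$$
By Cauchy–Schwarz, the last sum has modulus at most $\frac12A_{S'}(p)+\Delta(S')\|p\|^2$. Hence
$$A_{S'}(p)\le2\operatorname{Re}M_{S'}(p,p^*)+2\Delta(S')\|p\|^2.\tag{3.2}$$

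By the one-third trick, there are four shifted dyadic grids such that, for each $Q\in\mathcal D$, some square $S=S(Q)$ of these grids contains $3Q$ and has side $16\ell(Q)$. For a square of any of these grids, put
$$d(S)=\sum_{S'\text{ child of }S}\|M_{S'}\|_1-\|M_S\|_1\ge0.$$
By telescoping, the sum of $d$ over one grid is at most $kV$. Consequently
$$D_k(Q)=\sum_{S'\subset40Q}\Big(\frac{\ell(S')}{\ell(Q)}\Big)^{1/2}d(S')$$
is summable, where $S'$ runs over all four grids.

Fix $Q$. Take $p^*$ and $\Delta$ relative to $S=S(Q)$, let $S'$ run over the dyadic subsquares of $S$, and put $\rho(S')=\ell(S')/\ell(S)$. For a finite dyadic partition $\Pi$ of $S$, additivity gives
$$\sum_{S'\in\Pi}\Delta(S')=\sum\{d(S''):S''\subset S\text{ strictly contains a member of }\Pi\}.\tag{3.3}$$
In particular, $\sum_{S'}\rho(S')^{1/2}\Delta(S')\le CD_k(Q)$.

A *cutoff for $Q$* is a Lipschitz function $\phi$ with $0\le\phi\le1_{3Q}$ and $|\nabla\phi|\le C_1/\ell(Q)$. Put $\phi_{S'}=\inf_{S'}\phi$, so that $\phi_S=0$. For $S'\ne S$ put $b_{S'}=\phi_{S'}-\phi_{\widehat{S'}}$, so that $0\le b_{S'}\le C\rho(S')$.

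Write $S'\prec\Pi$ if $S'$ is strictly contained in a member of $\Pi$. Then
$$\phi=\sum_{S'\in\Pi}\phi_{S'}1_{S'}+\sum_{S'\prec\Pi}b_{S'}1_{S'}.$$
Sum (3.2) with these nonnegative coefficients and integrate by parts. This gives
$$\sum_{S'\in\Pi}\phi_{S'}A_{S'}(p)+\sum_{S'\prec\Pi}b_{S'}A_{S'}(p)\le C\int|\nabla\phi||H_{pp^*}|+C\Big(D_k(Q)+\sum_{S'\in\Pi}\Delta(S')\Big)\|p\|^2,\tag{3.4}$$
where $C$ depends only on $C_1$.

Give matrices the Hilbert–Schmidt norm, and put $\|\Psi\|_Q=\|\Psi\|_\infty+\ell(Q)^{1/2}[\Psi]_{C^{1/2}}$.

**Lemma 3.1.** *Let $\phi$ be a cutoff for $Q$, let $p_1,\dots,p_r\in\mathcal P_k$, and let $\Psi=(\Psi_{il})\in W^{1,4}_{\rm loc}$. Then*
$$\Big|\sum_{i,l}\int\bar\partial\Psi_{il}\;\phi H_{p_ip_l}\Big|\le C\|\Psi\|_Q\sum_i\alpha(p_i),$$
*where*
$$\alpha(p)=\int|\nabla\phi|\big(|H_{p^2}|+|H_{pp^*}|\big)+D_k(Q)\|p\|^2.$$
*The constant $C$ depends only on $C_1$, and not on $k$ or $r$.*

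*Proof.* Apply (3.4) with $\Pi=\{S\}$. Apply it also with $\Pi$ the $\nu$-th generation, multiply by $2^{-\nu/2}$, and sum over $\nu$. Together these give
$$\sum_{S'\ne S}\big(b_{S'}+\rho(S')^{1/2}\phi_{S'}\big)A_{S'}(p)\le C\alpha(p).$$
Now expand, generation by generation,
$$\phi\Psi=\sum_{S'\ne S}\big(\phi_{S'}\Psi(z_{S'})-\phi_{\widehat{S'}}\Psi(z_{\widehat{S'}})\big)1_{S'}.$$
The coefficient of $1_{S'}$ has norm at most $C\|\Psi\|_Q(b_{S'}+\rho(S')^{1/2}\phi_{S'})$. By (3.1), the matrix $(M_{S'}(p_i,p_l))$ has norm at most $\sum_iA_{S'}(p_i)$. Thus $\sum\int\phi\Psi_{il}\bar\partial H_{p_ip_l}$ satisfies the required bound.

So does $\sum\int\Psi_{il}H_{p_ip_l}\bar\partial\phi$, because the rank-one matrix $(H_{p_ip_l})$ has norm $\sum_i|H_{p_i^2}|$. Integration by parts finishes the proof. ∎

If $\Theta$ is supported in $3Q$, then $\|\mathcal C\Theta\|_Q\le C\ell(Q)^{1/2}\|\Theta\|_4$. Taking $r=1$ and $\Psi=\mathcal C\Theta$, we obtain by duality, for unit $p\in\mathcal P_k$,
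$$\frac{\|\phi H_{p^2}\|_1}{\ell(Q)}\lesssim\frac{\|\phi H_{p^2}\|_{4/3}}{\ell(Q)^{1/2}}\lesssim\int|\nabla\phi||H_p|+D_k(Q).\tag{3.5}$$
The constants here depend on $k$ and $C_1$.

### Decay of determinants

Let $t_1(Q)\ge\dots\ge t_k(Q)$ be the eigenvalues of the Hermitian form
$$G_Q(p)=\sigma_Q(H_{p^2})=\frac1{\ell(Q)}\int_{3Q}|h||p(F)|^2$$
on $\mathcal P_k$. Note that $G_Q\le2G_{\widehat Q}$. For fixed $j<k$, let $\bar t(Q)$ be the geometric mean of $t_{j+1}(Q),\dots,t_k(Q)$. Then
$$\gamma_{2k}(Q)\lesssim t_k(Q)\le\bar t(Q)\le t_{j+1}(Q)\lesssim\gamma_j(Q).\tag{3.6}$$
For the last inequality, apply the minimax principle to the subspace $P\cdot\mathcal P_{k-j}$, where $P$ attains $\gamma_j(Q)$.

**Lemma 3.2.** *For each $j$ there is $k\ge8j$ such that*
$$t_k(Q)>2D_k(\widehat Q)\quad\Longrightarrow\quad\bar t(Q)\le\tfrac18\,\bar t(\widehat Q).$$

*Proof.* Normalize $\ell(Q)=1$ and write $G=G_{\widehat Q}$. All constants in this proof are absolute. The hypothesis gives $G(p)>D_k(\widehat Q)\|p\|^2$ for $p\ne0$.

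We apply Lemma 3.1 to $\widehat Q$, with a standard cutoff $\phi$ equal to $1$ on $3Q$. The Hermitian form $G(p)-G(p^*)$ changes sign under $p\mapsto p^*$. It is therefore nonnegative on a subspace of dimension $r\ge k/2$. On this subspace, Cauchy–Schwarz gives $\alpha(p)\le CG(p)$.

Choose a $G$-orthonormal basis $p_1,\dots,p_r$ of the subspace, and put $\mathbf H=(\phi H_{p_ip_l})$. There is a matrix function $\Theta$ with $\|\Theta\|\le1_{3\widehat Q}$ such that
$$\sum_iG_Q(p_i)\le\int\|\mathbf H\|=\int\Theta\cdot\mathbf H.$$
Let the subscript $\tau$ denote radial mollification at scale $\tau\le1$. The function $\Psi=\mathcal C\Theta$ is bounded in $C^{3/4}$, so $\|\Psi-\Psi_\tau\|_{\widehat Q}\le C\tau^{1/4}$. By Lemma 3.1,
$$\Big|\int(\Theta-\Theta_\tau)\cdot\mathbf H\Big|\le C\tau^{1/4}r.$$

Since the $p_i$ are $G$-orthonormal, Cauchy–Schwarz shows that $\mathbf H_\tau(z)$ has operator norm at most $C\tau^{-2}$. Its Hilbert–Schmidt norm is then at most $C\tau^{-2}\sqrt r$, and so
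$$\Big|\int\Theta_\tau\cdot\mathbf H\Big|=\Big|\int\Theta\cdot\mathbf H_\tau\Big|\le C\tau^{-2}\sqrt r.$$
Taking $\tau=r^{-2/9}$ gives $\sum_iG_Q(p_i)\le Cr^{17/18}$. Hence $G_Q\le\epsilon G$ on a subspace of dimension at least $r/2\ge k/4$, where $\epsilon=Ck^{-1/18}$.

Let $X$ be the span of the eigenvectors of $G$ for its $k-j$ smallest eigenvalues. It meets the preceding subspace in dimension at least $k/4-j\ge k/8$. By interlacing, if $\epsilon<1$,
$$\bar t(Q)^{k-j}\le\det(G_Q|_X)\le2^{k-j}\epsilon^{k/8}\det(G|_X)=2^{k-j}\epsilon^{k/8}\,\bar t(\widehat Q)^{k-j}.$$
Choose $k$ so large that $2\epsilon^{1/8}\le1/8$. ∎

## 4. The logarithmic estimate

**Proposition 4.1.** *Given $j\ge1$ and $C_0\ge1$, there is $j'=j'(j,C_0)$ with the following property. Let $\Lambda:\mathcal D\to[1,\infty)$ satisfy $\Lambda(\widehat Q)\le C_0\Lambda(Q)$. Suppose that, for some $C_2\ge1$, some integer $s\ge0$ and some summable $B$,*
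$$\gamma_j(Q)\le\exp\big(C_2\Lambda(Q)\big)\big(\gamma_{j'}(Q^{(s)})+B(Q)\big)\qquad(Q\in\mathcal D).\tag{4.1}$$
*Then $\gamma_{j'}\Lambda^{-2}$ is summable, with a constant depending only on $j,C_0,C_2,s$ and the constant of $B$.*

It is essential that $j'$ does not depend on $C_2$.

*Proof.* Take $k$ from Lemma 3.2, choose an integer $K$ with $2^K\ge8C_0^2$, and put $k'=2k+K$ and $j'=4k+K$.

Choose $\ell_0$ so large that $\sum_{\ell(Q)\ge\ell_0}\sigma_Q(h)\le V$. Call $R\in\mathcal D$ a *root* if $\ell(R)\ge\ell_0$ or $t_k(R)\le2D_k(\widehat R)$. Then $\sum_{\text{roots}}t_k(R)\lesssim V$.

Assign each square to the smallest root containing it. This partitions $\mathcal D$ into trees. By Lemma 3.2,
$$\bar t(Q)\le\tfrac18\,\bar t(\widehat Q)\quad\text{whenever $Q$ is not a root}.\tag{4.2}$$

Let $T$ be a finite subtree of the tree of $R$, containing $R$. It suffices to prove
$$\sum_{Q\in T}\frac{\gamma_{j'}(Q)}{\Lambda(Q)^2}\lesssim t_k(R)+\sum_{Q\in T}\big(D_{k'}(Q)+B(Q^{(3)})\big).\tag{4.3}$$
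Depth is counted from $R$. Let $P=p^2$, where $p\in\mathcal P_k$ is a unit polynomial attaining $t_k(R)$. Thus $\sigma_R(H_P)=t_k(R)$.

**Step 1: a dominating measure.** We construct a positive measure $\mu$ with
$$t_k(R)\le\mu(R),\qquad\|\mu\|\lesssim t_k(R)+\sum_{Q\in T}D_{k'}(Q),\tag{4.4}$$
such that
$$\Big|\int\psi\,\bar\partial H_{P^2q}\Big|\lesssim\|\psi\|_Q\,\mu(7Q).\tag{4.5}$$
Here $Q\in T$ has depth at least $3$, the function $\psi$ vanishes outside $5Q$, and $q\in\mathcal P_{K+1}$ is a unit polynomial.

Use the forms of Section 3 on $\mathcal P_{k'}$, with $S=S(R)$. Put $m(S')=\sum_{i=0}^KA_{S'}(Pw^i)$. By (3.1), $|M_{S'}(P,Pq)|\le m(S')$.

For $Q\in T$ of depth at least $3$, let $\mathcal N(Q)$ consist of the dyadic subsquares of $S$ of side $\ell(Q)$ that meet $5Q$. They lie in $7Q\subset2R$. For $\nu\ge0$, let $\mathcal T_\nu$ consist of

* all dyadic subsquares of $S$ of side at least $\ell(R)/8$;
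* the members of the families $\mathcal N(Q)$, together with their descendants for $\nu$ generations.

This family is closed under taking parents in $S$. The children of its members that do not belong to it form a partition $\Pi_\nu$ of $S$.

Let $\mu_\nu$ have mass $m(S')$ at $z_{S'}$ for each $S'\in\Pi_\nu$ contained in $2R$. Apply (3.3) and (3.4) to the polynomials $Pw^i$, with a cutoff for $R$ equal to $1$ on $2R$. The integral terms are $\lesssim\sigma_R(H_P)$, so
$$\|\mu_\nu\|\lesssim t_k(R)+\sum_{S'\in\mathcal T_\nu}d(S').$$
Let $\mu$ be the sum of $\sum_\nu2^{-\nu/2}\mu_\nu$ and a mass $t_k(R)$ at $z_R$. Then (4.4) follows from the definition of $D_{k'}$.

To prove (4.5), expand $\psi$ by successive dyadic differences, starting from $\mathcal N(Q)$. The coefficients in generation $\nu$ are $\lesssim2^{-\nu/2}\|\psi\|_Q$. Each square $S'$ of that generation is a union of members of $\Pi_\nu$, so $|M_{S'}(P,Pq)|\le\mu_\nu(S')$. Summation gives (4.5).

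**Step 2: a tail estimate.** For $Q\in T$ of depth $\kappa$, put
$$\mu^*(Q)=\sum_{\nu=0}^\kappa2^{-\nu K}\mu(7Q^{(\nu)}).$$
We claim that
$$\gamma_{j'}(Q)\lesssim\mu^*(Q).\tag{4.6}$$
For $\kappa<3$, this follows from $\sigma_Q(H_P)\le4t_k(R)$.

Let $\kappa\ge3$. Choose standard smooth cutoffs $\chi_\nu$ equal to $1$ on $4Q^{(\nu)}$ and vanishing outside $5Q^{(\nu)}$. For $H=H_{P^2q}$, the Cauchy–Pompeiu formula gives, on $3Q$,
$$H=\mathcal C(\chi_0\bar\partial H)+\mathcal C\Big(\sum_{\nu=1}^{\kappa-3}(\chi_\nu-\chi_{\nu-1})\bar\partial H+H\bar\partial\chi_{\kappa-3}\Big).$$
The second term is holomorphic in the interior of $4Q$ and linear in $q$. Choose a unit $q\in\mathcal P_{K+1}$ for which its first $K$ Taylor coefficients at $z_Q$ vanish. In that term, the Cauchy kernel can then be replaced by
$$\frac1{\pi(z-\zeta)}\Big(\frac{z-z_Q}{\zeta-z_Q}\Big)^K.$$

For $z\in3Q$, the product of this kernel with $\chi_\nu-\chi_{\nu-1}$ has $\|\cdot\|_{Q^{(\nu)}}$-norm $\lesssim2^{-\nu K}/\ell(Q)$. By (4.5), the $\nu$-th summand contributes $\lesssim2^{-\nu K}\mu(7Q^{(\nu)})$ to $\sigma_Q(H)$. The summand $H\bar\partial\chi_{\kappa-3}$ contributes $\lesssim2^{-\kappa K}t_k(R)$.

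For the first term, apply (4.5) to $\psi=\chi_0\,\mathcal C\Theta/\ell(Q)$, where $|\Theta|\le1_{3Q}$. By duality, this term contributes $\lesssim\mu(7Q)$. Since $P^2q\in\mathcal P_{j'}$ has norm comparable to $1$, (4.6) follows.

**Step 3: summation.** For $Q'\in\mathcal D$ with $\ell(Q')\le\ell(R)$, put
$$u(Q')=\max\{\bar t(Q):Q\in T,\ \ell(Q)=\ell(Q'),\ Q'\subset7Q\},$$
where the empty maximum is zero. By (4.2), $u$ decreases by a factor of at least $8$ from parent to child. Thus $\sum_{Q''\subset Q'}u(Q'')\le2u(Q')$. Considering maximal squares, we get for every $\tau>0$
$$\sum_{Q':\,u(Q')\le\tau\mu(Q')}u(Q')\le2\tau\|\mu\|.\tag{4.7}$$

For $Q\in T$, choose a dyadic square $Q^\bullet\subset7Q$ of the same size with $\mu(Q^\bullet)\ge\mu(7Q)/49$. The map $Q\mapsto Q^\bullet$ is at most $49$-to-one. Call $Q$ *low* if $u(Q^\bullet)\le\mu(Q^\bullet)$.

We have $\bar t(Q)\le u(Q^\bullet)$. By (4.7) and (4.2), the sum of $\bar t$ over the low squares and their descendants in $T$ is $\lesssim\|\mu\|$. By (3.6), their contribution to (4.3) is acceptable.

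Let $T'$ consist of the remaining squares. It is closed under taking parents in $T$. By (4.6), it remains to bound
$$X=\sum_{Q\in T'}\mu^*(Q)\Lambda(Q)^{-2}.$$
For $Q\ne R$ we have $\mu^*(Q)=\mu(7Q)+2^{-K}\mu^*(\widehat Q)$. Since $4C_0^22^{-K}\le1/2$, it follows that
$$X\le2\sum_{Q\in T'}\mu(7Q)\Lambda(Q)^{-2}.$$
On the right side:

* the squares with $\mu(7Q)\le\mu^*(Q)/4$ contribute at most $X/2$, which we absorb;
* the squares of depth less than $s+3$ contribute $\lesssim\|\mu\|$;
* the squares with $\mu(7Q)\le B(Q^{(3)})$ contribute at most $2\sum_TB(Q^{(3)})$.

Let $Q$ be any other square of $T'$. Each square $\widetilde Q$ in the maximum defining $u(Q^\bullet)$ satisfies $3\widetilde Q\subset3Q^{(3)}$. By (3.6), (4.1) and (4.6),
$$u(Q^\bullet)\le8\bar t(Q^{(3)})\lesssim e^{C\Lambda(Q)}\big(\mu^*(Q^{(s+3)})+B(Q^{(3)})\big)\lesssim e^{C\Lambda(Q)}\mu(Q^\bullet).$$
The last step uses $\mu^*(Q^{(s+3)})\le2^{(s+3)K}\mu^*(Q)$.

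Since $Q$ is not low, there is an integer $i\ge0$ with $2^i<u(Q^\bullet)/\mu(Q^\bullet)\le2^{i+1}$. The preceding estimate gives $\Lambda(Q)\gtrsim1+i$. For each fixed $i$, (4.7) gives $\sum\mu(Q^\bullet)\lesssim\|\mu\|$. These squares therefore contribute $\lesssim\|\mu\|\sum_i(1+i)^{-2}$. Together with (4.4), this proves (4.3). ∎

**Proof of Theorem C.** Suppose that $\mathrm S(j,N)$ holds with $N\ge3$. Apply Proposition 4.1 with $\Lambda=\log N$ and $B=\gamma_j/N$. It gives
$$\mathrm S(j,N)\ \Longrightarrow\ \mathrm S(j',C_j\log^2N).\tag{4.8}$$

Now let $F=f_i$, and let $h$ be supported where $\operatorname{dist}(z,\partial\Omega)>\varepsilon$. Since $h=\mathcal C\bar\partial h$, we have $\|h\|_1\lesssim V$. The sum of $\sigma_Q(h)$ over the squares of side $\ell$ is therefore $\lesssim V/\ell$.

Cauchy's estimate, with the polynomial $(w-F(z_Q))^2$ on small squares, gives
$$\gamma_3(Q)\lesssim\min\big(1,\ell(Q)/\varepsilon\big)^2\sigma_Q(h).$$
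Thus $\mathrm S(3,C/\varepsilon)$ holds on the smaller open set. Apply (4.8) $m+1$ times, and then apply Proposition 2.1. ∎

## 5. A geometric criterion

**Proposition 5.1.** *Let $U_1,\dots,U_m\subset\Omega$ be open sets covering almost all of $\Omega$. Suppose that there are numbers $L_i(Q)\ge1$ and $|c_i(Q)|\le1$, and constants $C_0\ge1$, $a>0$, $s$ and $(C_k)$, with the following properties.*

**(G1)** $C_0^{-1}L_i(Q)\le L_i(\widehat Q)\le C_0L_i(Q)$.

**(G2)** $\ell(Q)^{-1/2}\|F-c_i(Q)\|_{L^4(3Q\cap U_i)}\le C_0L_i(Q)^{-a}$.

**(G3)** *For every $Q$, every $k$ and every unit $p\in\mathcal P_k$, there is a cutoff $\phi$ for $Q^{(s)}$, with constant at most $C_k$ and equal to $1$ on $3Q$, such that for each $i$*
$$|p(F)|\ge\exp(-C_kL_i(Q))\quad\text{a.e. on }U_i\cap\{\nabla\phi\ne0\}.$$

*Then $F$ satisfies $\mathrm S(k,N)$ for some $k,N$ depending only on $m$ and these constants.*

*Proof.* Let $\Lambda_1(Q)\ge\dots\ge\Lambda_m(Q)$ be the numbers $L_i(Q)$ in decreasing order. Each $\Lambda_r$ satisfies (G1). Let $W_r(Q)$ be the union of the sets $U_i$ corresponding to the first $r$ of them.

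We show by induction on $r$ that there are $j_r$ and unit polynomials $P_{r,Q}\in\mathcal P_{j_r}$ for which
$$B_r(Q)=\frac1{\ell(Q)}\int_{3Q\cap W_r(Q)}|H_{P_{r,Q}}|$$
is summable. The case $r=0$ is trivial, and the case $r=m$ proves the proposition.

Assume the claim for $r-1$. Put $j=2j_{r-1}$ and $j'=j'(j,C_0)$. Given $Q$, let $R=Q^{(s)}$, let $p$ attain $\gamma_{j'}(R)$, and take $\phi$ from (G3).

If $U_i$ is not one of the sets forming $W_{r-1}(R)$, then $L_i(R)\le\Lambda_r(R)$, and so $L_i(Q)\lesssim\Lambda_r(Q)$. Hence $|h|\le e^{C\Lambda_r(Q)}|H_p|$ almost everywhere on $\{\nabla\phi\ne0\}\setminus W_{r-1}(R)$. Applying (3.5) to $P_{r-1,R}$ gives
$$\gamma_j(Q)\lesssim\int|\nabla\phi||H_{P_{r-1,R}}|+D_j(R)\lesssim e^{C\Lambda_r(Q)}\gamma_{j'}(R)+B_{r-1}(R)+D_j(R).$$
By Proposition 4.1, $B=\gamma_{j'}\Lambda_r^{-2}$ is summable.

Apply Proposition 4.1 again, this time with $j'$ in place of $j$ and with $\Lambda=1+\log\Lambda_r$. Its hypothesis holds because $\gamma_{j'}\le e^{2\Lambda}B$. We obtain $j''$ such that $\gamma_{j''}(1+\log\Lambda_r)^{-2}$ is summable.

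Finally, let $q$ attain $\gamma_{j''}(\widehat Q)$, and let $P_{r,Q}$ be the normalization of $q^2\prod_i(w-c_i(Q))$. Hölder's inequality, (G2) and (3.5) give
$$B_r(Q)\lesssim\Lambda_r(Q)^{-a}\big(\gamma_{j''}(\widehat Q)+D_{j''}(\widehat Q)\big).$$
This is summable, since $\Lambda_r(Q)^{-a}\lesssim(1+\log\Lambda_r(\widehat Q))^{-2}$. ∎

We shall verify (G3) using the following standard minimum-modulus estimate.

**Lemma 5.2.** *Let $U\ne\mathbb C$ be a simply connected domain with Green function $\mathcal G$. Let $u$ be holomorphic on $U$, with $|u|\le1$ and $|u(z_0)|\ge e^{-\lambda}$. Then the zeros $\zeta$ of $u$ satisfy $\sum\mathcal G(z_0,\zeta)\le\lambda$. Moreover, there is a harmonic function $v\ge0$ with $v(z_0)\le2\lambda$ such that, for $0<\eta\le1/2$,*
$$\log\frac1{|u|}\le Cv\log\frac1\eta$$
*outside the pseudohyperbolic discs of radius $\eta$ about the zeros.*

*Proof.* We may take $U$ to be the unit disc and $z_0=0$. Write $u$ as a Blaschke product times a zero-free function $u_0$. The first assertion is then immediate. Put
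$$v(z)=-\log|u_0(z)|+\sum_\zeta(1-|\zeta|^2)\operatorname{Re}\frac{1+\bar\zeta z}{1-\bar\zeta z}.$$
If $t$ is the modulus of the Blaschke factor for $\zeta$, then $1-t^2$ is at most the corresponding summand. Also $\log(1/t)\le C(1-t^2)\log(1/\eta)$ for $\eta\le t\le1$. Finally, $1-|\zeta|^2\le2\log(1/|\zeta|)$ gives the bound on $v(0)$. ∎

## 6. Proof of Theorem A

After a Möbius transformation, the curve $\Gamma$ passes through $\infty$. We work on the connected open set $\Omega=\mathbb C\setminus E$. If $\infty\notin E$, it is a removable singularity for the solutions.

Let $F$ be holomorphic on $\Omega$ with $|F|\le1$. If $F$ is constant, then $\gamma_2=0$. Otherwise, by Propositions 2.1 and 5.1, it suffices to verify (G1)–(G3) for the two sides $U_\pm$ of $\Gamma$, with constants depending only on $M$ and, in (G3), on $k$.

### Classical facts

There is a bi-Lipschitz homeomorphism $\Phi$ of the plane with $\Phi(\mathbb R)=\Gamma\cap\mathbb C$ and constant depending only on $M$ [16, 9]. Put $U_\pm=\Phi(\{\pm y>0\})$. By Koebe's theorem, $\Phi$ is also bi-Lipschitz for the hyperbolic metrics.

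Let $z_0=\Phi(x_0+iy_0)\in U_+$, and let $I$ be an interval centred at $x_0$ with length comparable to $y_0$. Let $\omega(X)$ be the harmonic measure of $\Phi(X)$ in $U_+$ from $z_0$. We use Lavrentiev's $A_\infty$ theorem and two standard estimates; see [9, 10].

**(H1)** We have $\omega(I)\ge c$. There is $\theta\in(0,1]$ such that, for intervals $J\subset I$ and measurable $X\subset J$,
$$\frac{\omega(X)}{\omega(J)}\le C\Big(\frac{|X|}{|J|}\Big)^\theta,\qquad\frac{|X|}{|J|}\le C\Big(\frac{\omega(X)}{\omega(J)}\Big)^\theta.$$

**(H2)** If $[x-y,x+y]\subset I$, then $\omega([x-y,x+y])\le C\mathcal G(z_0,\Phi(x+iy))$.

**(H3)** If $v\ge0$ is harmonic on $U_+$, then
$$\omega\Big\{x\in I:\sup_{0<y<|I|}v(\Phi(x+iy))>t\Big\}\le\frac{Cv(z_0)}t.$$

The same statements hold for $U_-$.

### Verification of (G1) and (G2)

For $z\in U_\pm$, let $\mathcal B(z)$ be the closed hyperbolic disc of radius $1$ about $z$, and put
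$$\lambda(z)=1+\log\frac2{\sup_{\mathcal B(z)}|F-F(z)|}\in[1,\infty).$$
If $z,z'$ are at hyperbolic distance $d$, repeated use of the three-circles theorem gives
$$\sup_{\mathcal B(z')}|F-F(z)|\le C\exp\big(-ce^{-Cd}\lambda(z)\big).\tag{6.1}$$
In particular, $\lambda(z)$ and $\lambda(z')$ are comparable when $d$ is bounded.

For $Q\in\mathcal D$, write $\ell=\ell(Q)$ and $\Phi^{-1}(z_Q)=x_Q+iy_Q$. Put
$$r_Q=\ell+|y_Q|,\qquad a_Q^\pm=\Phi(x_Q\pm ir_Q),$$
$$c_\pm(Q)=F(a_Q^\pm),\qquad L_\pm(Q)=\Big(\frac{r_Q\,\lambda(a_Q^\pm)}\ell\Big)^2.$$
The numbers $r_Q$ and $r_{\widehat Q}$ are comparable, and the points $a_Q^\pm$ and $a_{\widehat Q}^\pm$ are at bounded hyperbolic distance. This proves (G1).

Choose $A=A(M)\ge1$ so that $|x-x_Q|,|y-y_Q|\le A\ell$ on $\Phi^{-1}(3Q)$. Call $Q$ a *boundary square* if $|y_Q|\le10A\ell$, and an *interior square* otherwise. Fix a side, omit the sign, and write $\lambda=\lambda(a_Q)$ and $L=L(Q)$.

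For a boundary square, (6.1) gives a constant $b>0$ such that, on $3Q\cap U$,
$$|F(\Phi(x+iy))-c(Q)|\le C\exp\big(-c(|y|/\ell)^b\lambda\big).$$
Integrating, $\ell^{-2}\int_{3Q\cap U}|F-c(Q)|^4\lesssim\lambda^{-1/b}$. Here $L$ is comparable to $\lambda^2$, so (G2) holds.

For an interior square, $3Q$ lies on one side of $\Gamma$, within hyperbolic distance $C\ell/r_Q$ of the corresponding point $a_Q$. By (6.1) and Schwarz's lemma, $|F-c(Q)|\lesssim e^{-c\lambda}\ell/r_Q\lesssim L^{-1/2}$ on $3Q$. This completes the proof of (G2).

### Verification of (G3)

We use two concentric squares in the $(x,y)$-plane.

* For a boundary square, their centre is $(x_Q,0)$ and their half-sides are $11A\ell$ and $12A\ell$.
* For an interior square, their centre is $(x_Q,y_Q)$ and their half-sides are $A\ell$ and $2A\ell$.

In both cases the inner square contains $\Phi^{-1}(3Q)$. Consider the vertical and horizontal sections of the outer square that miss the inner square. Call such a section *good* if $|p(F\circ\Phi)|\ge\exp(-C_kL_\pm(Q))$ at all its points with $\pm y>0$.

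We show that, for suitable $C_k$, the bad sections in each direction have coordinates in a set of length at most $\ell/2$. By (1.1), it suffices to treat one side $U$ and one factor $u=(F-w)/3$ with $|w|\le2$, provided the exceptional length can be made an arbitrarily small multiple of $\ell$.

By the definition of $\lambda$, there is $z_0\in\mathcal B(a_Q)$ with $|u(z_0)|\ge e^{-2\lambda}$. Apply Lemma 5.2 with
$$\eta=(\epsilon L^{-1/2})^{1/\theta},$$
where $\epsilon>0$ is small. The exceptional disc about a zero $\Phi(x+iy)$ pulls back to a set of diameter $\lesssim\eta|y|$.

*Horizontal sections, and all sections for an interior square.* Those on the chosen side stay at bounded hyperbolic distance from $z_0$. On them, $v\lesssim\lambda$ by Harnack's inequality. Only $O(\lambda)$ exceptional discs can meet them. These discs exclude coordinates of total length $\lesssim\lambda\eta r_Q\le\epsilon\ell$.

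*Vertical sections for a boundary square.* Take $I$ of length a sufficiently large multiple of $\ell$. By (H1) and (H2), the projections of the exceptional discs that meet the outer square have total $\omega$-measure
$$\lesssim\eta^\theta\sum_\zeta\mathcal G(z_0,\zeta)\lesssim\eta^\theta\lambda\le\epsilon.$$
By (H3), after discarding a further set of $\omega$-measure $\lesssim\epsilon$, we have $v\le\lambda/\epsilon$ on the part of each section lying on the chosen side. By (H1), the discarded coordinates have total length $\lesssim\epsilon^\theta\ell$.

On every remaining section,
$$\log\frac1{|u|}\le C_\epsilon\lambda\log(2L)\le C'_\epsilon L.$$
Choosing $\epsilon$ small in terms of $k$ and $M$ proves the assertion about bad sections.

We can now choose Lipschitz functions $\phi_1(x)$ and $\phi_2(y)$ with values in $[0,1]$, equal to $1$ on the projections of the inner square and to $0$ off the projections of the outer square. We take their derivatives to be bounded by $2/\ell$ and to vanish almost everywhere on the bad coordinates. Then $\phi(\Phi(x+iy))=\phi_1(x)\phi_2(y)$ satisfies (G3), with $s=s(M)$. This proves Theorem A. ∎

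## 7. Proof of Theorem B

Let $\Omega=\mathbb C\setminus E$. As before, we may assume that $F$ is nonconstant. We verify (G1)–(G3) with $m=1$ and $U_1=\Omega$.

**Geometry.** Fix a small dyadic number $\kappa=\kappa(c_0)$. For dyadic $r$, take the union of the closed dyadic squares of side $\kappa r$ that are within distance $\kappa r$ of $E$. By uniform disconnectedness, its components have diameter at most $r/10$, provided $\kappa$ is small. Fill in their holes, and call the components of the resulting set *islands*.

Let $Z_r$ be the closure of the complement of the islands. Then:

* $Z_{2r}\subset Z_r$ and $\operatorname{dist}(Z_r,E)\ge\kappa r$;
* every point of the plane is within distance $r/10$ of $Z_r$;
* every point at distance greater than $r$ from $E$ belongs to $Z_r$.

The first two properties show that $E$ is porous. The usual subdivision argument then gives $b>0$ such that
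$$\big|\{z\in3Q:\operatorname{dist}(z,E)\le t\ell(Q)\}\big|\lesssim t^b\ell(Q)^2.\tag{7.1}$$

Two points of $Z_r$ at distance $O(r)$ can be joined in $Z_r$ by following the segment between them and detouring along the boundaries of islands. This path has diameter $O(r)$. The points are therefore joined by a Harnack chain of boundedly many discs in $\Omega$, with radii comparable to $r$.

**Conditions (G1) and (G2).** Write $\ell=\ell(Q)$ and choose $a_Q\in Z_\ell\cap3Q$. Put
$$\lambda=1+\log\frac2{\sup_{|z-a_Q|\le\kappa\ell/4}|F(z)-F(a_Q)|},\qquad L(Q)=\lambda^2,\qquad c(Q)=F(a_Q).$$
The three-circles theorem along the chains just described gives (G1).

A point $z\in3Q$ with $\operatorname{dist}(z,E)\ge t\ell$, where $t\le1$, is joined to $a_Q$ by a Harnack chain of length $O(\log(2/t))$, passing through the successive sets $Z_r$. Hence
$$|F(z)-c(Q)|\le C\exp(-ct^C\lambda).$$
Together with (7.1), this gives (G2).

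**Condition (G3).** Let $Y$ be the union of $\overline{3Q}$ and the islands of scale $\ell$ that meet it. Then $\partial Y\subset Z_\ell$. The zone
$$\{z:0<\operatorname{dist}(z,Y)\le\kappa\ell/4\}$$
lies in $5Q$. It is covered by boundedly many discs $B(\zeta,\kappa\ell/2)$ with $\zeta\in Z_\ell$.

Let $u=(F-w)/3$ with $|w|\le2$. By the definition of $\lambda$ and the three-circles theorem, each of these discs contains a point where $|u|\ge e^{-C\lambda}$. Apply Lemma 5.2 in $B(\zeta,\kappa\ell)$, with $\eta=\epsilon/\lambda$ and $\epsilon$ small in terms of $k$ and $c_0$.

By Harnack's inequality and (1.1), we obtain $|p(F)|\ge\exp(-C_k\lambda^2)$ on the zone, outside discs whose diameters add up to at most $\kappa\ell/8$.

Choose a Lipschitz function $\phi_1$ that decreases from $1$ to $0$ on $[0,\kappa\ell/4]$ and vanishes thereafter. We can arrange that $|\phi_1'|\le8/(\kappa\ell)$, and that $\phi_1$ is constant on the range of $\operatorname{dist}(\cdot,Y)$ over each exceptional disc. Then $\phi=\phi_1(\operatorname{dist}(\cdot,Y))$ satisfies (G3) with $s=1$.

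Propositions 5.1 and 2.1 now give Theorem B. ∎
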